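\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[The parametric h-principle for Lagrangian caps]{The parametric h-principle for Lagrangian caps and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that exact Lagrangian embeddings with a loose negative end satisfy the parametric h-principle in symplectic manifolds of dimension at least six. In particular, formally isotopic exact Lagrangian caps of a loose Legendrian are Hamiltonian isotopic. As applications, formally isotopic exact symplectomorphisms of a flexible Weinstein manifold are symplectically isotopic, and a flexible Weinstein domain is Hamiltonian displaceable in its completion whenever it is smoothly displaceable.
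\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about the classification, up to Hamiltonian isotopy, of Lagrangian submanifolds with a concave Legendrian boundary.

An exact symplectic manifold $(X^{2n},\omega=d\lambda)$ has a \emph{negative end} if it contains a closed subset $(0,1]\times Y$ on which $\lambda=w\alpha$. Here $(Y,\alpha)$ is a closed contact manifold and $w$ is the coordinate on $(0,1]$. For example, $\R^{2n}\setminus\{0\}$ has a negative end modelled on the standard sphere. A Lagrangian has \emph{negative end} $\Lambda$ if for small $w$ it is the cylinder over a closed Legendrian $\Lambda\subset Y$. It is called a \emph{cap} if it has no other end.

We fix an $n$-manifold $L$ without boundary which contains $(0,1]\times\Lambda$ as a closed subset. Outside a compact subset of $L$ we also fix a Lagrangian embedding $f_\infty$ into $X$. It is the inclusion on the cylinder, and it sends the other ends of $L$, if any, away from the negative end of $X$. We assume that $f_\infty^*\lambda=dg$ for a fixed function $g$ on $L$ which vanishes on the cylinder.

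A \emph{formal Lagrangian embedding} is a proper embedding $f:L\to X$ with a path of monomorphisms $F_s:TL\to TX$ over $f$ such that $F_0=df$ and $F_1^*\omega=0$. It is \emph{genuine} at the points where this path is constant. We always require it to be genuine and equal to $f_\infty$ outside a compact set, which is the same for all members of a family. A Lagrangian embedding is \emph{exact} if $f^*\lambda-dg$ is the differential of a compactly supported function. A path of exact Lagrangian embeddings is induced by a compactly supported Hamiltonian isotopy of $X$.

We say that the negative end is \emph{loose} if $\Lambda$ has pairwise disjoint loose charts in the sense of Murphy \cite{Mu12}, one for each connected component of $L$. Eliashberg and Murphy discovered that Lagrangians with such an end are abundant.

\begin{thm}\cite{EMu13}\label{caps}
Let $n\geq4$, let $X$ be simply connected and let $L$ be connected, with a loose negative end. A proper Lagrangian immersion of $L$ which is embedded at infinity and has zero self-intersection index is Hamiltonian regularly homotopic to an embedding.
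\end{thm}

They also treat $n=3$ under an extra assumption; see \cite{Yo16} as well. Their proof cancels double points in pairs, and it gives no information on uniqueness.

\begin{quest}\label{q}
Is an exact Lagrangian with a loose negative end determined, up to Hamiltonian isotopy, by its formal isotopy class?
\end{quest}

To our knowledge this question has remained open. The closest results concern regular Lagrangians, those which are tangent to the Liouville field of a Weinstein structure. Eliashberg, Ganatra and Lazarev \cite{EGL20} classify the flexible ones up to ambient symplectomorphism, and Lazarev \cite{La20} proves existence theorems for regular caps. These results use the flexible Weinstein theory of Cieliebak and Eliashberg \cite{CE12}. That theory does not apply to an arbitrary cap, and it does not tell whether the symplectomorphisms it produces are symplectically isotopic to the identity.

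Our approach comes from a different flexibility property of loose Legendrians, due to Liu.

\begin{thm}\cite{Liu20}
In a contact manifold of dimension at least five, every closed loose Legendrian lies on a contractible positive loop of Legendrian embeddings.
\end{thm}

Liu starts from an observation of Colin, Ferrand and Pushkar \cite{CFP17}: zigzags allow a front to have positive slope all the way around a circle, and rotating such a front is a positive loop. He covers the Legendrian by annuli and rotates zigzags around them at high speed. We perform these rotations inside a Lagrangian, at a speed which depends on the angular momentum. They absorb an arbitrarily large jump of the primitive of $\lambda$ in an arbitrarily thin region. This leads to the main result.

\begin{thm}\label{main}
Suppose that $n\geq3$ and that the negative end is loose. Let $(f_k)_{k\in\D^m}$, $m\geq0$, be a family of formal Lagrangian embeddings which are genuine and exact for $k\in\partial\D^m$. Then this family is homotopic, relative to $\partial\D^m$, to a family of exact Lagrangian embeddings.
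\end{thm}

In other words, the inclusion of the exact Lagrangian embeddings into the formal ones is a weak homotopy equivalence. No assumption is made on $\pi_1(X)$ or on the size of $X$, and the proof does not use Theorem~\ref{caps}. The case $m=1$ answers Question~\ref{q}.

\begin{cor}
For $n\geq3$, two exact Lagrangian embeddings with a loose negative end are related by a compactly supported Hamiltonian isotopy if and only if they are formally isotopic.
\end{cor}

Our applications concern flexible Weinstein domains, which are obtained from subcritical ones by attaching critical handles along a loose link. Existence theorems for their symplectic embeddings and for their symplectomorphisms are proved in \cite{EMu13} and \cite[Chapter 14]{CE12}. We obtain the corresponding uniqueness. Formal symplectic embeddings are defined in the same way as formal Lagrangian ones; see Subsection~\ref{formal}.

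\begin{thm}\label{domains}
Let $W$ be a flexible Weinstein domain of dimension $2n\geq6$ with skeleton $K$, and let $X^{2n}$ be any exact symplectic manifold without boundary. A $\D^m$-family of formal symplectic embeddings $W\to X$ which is genuine and exact over $\partial\D^m$ is homotopic, relative to $\partial\D^m$, to a family which is genuine and exact near $K$.
\end{thm}

\begin{cor}\label{appl}
Let $\widehat W$ be the completion of such a domain.
\begin{itemize}
\item[(i).] Two exact symplectomorphisms of $\widehat W$ are isotopic through symplectomorphisms if and only if their restrictions to $W$ are formally isotopic. No condition is imposed on supports.
\item[(ii).] The domain $W$ can be displaced from itself by a compactly supported Hamiltonian isotopy of $\widehat W$ if and only if it can be displaced by a smooth isotopy.
\end{itemize}
\end{cor}

Some other ingredients of the proof have precedents. Legendrian surgery along loose links is studied level by level in \cite{CE12}, and we slice a Lagrangian in a similar spirit. In dimension four, Dimitroglou Rizell \cite{DR24} approximates totally real concordances by Lagrangian ones after stabilizing their ends. The small energy isotopies of Nakamura \cite{Na21} are a Legendrian relative of our absorption of jumps.

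\textbf{Organisation of the paper:} Section 1 contains the rotation lemma and the h-principles of Murphy and Gromov on which we rely. Theorem~\ref{main} is proved in Section 2. Section 3 is devoted to flexible Weinstein domains.

\section{Basic definitions in Symplectic and Contact Geometry}

Families are smooth, and relative conditions are understood to hold on a neighborhood of the set in question. The Hamiltonian vector field of $H$ is given by $\iota_{X_H}\omega=dH$. On a cotangent bundle with base coordinates $y$ and fiber coordinates $\eta$ we use $\omega=dy\wedge d\eta$.

We equip $J^1\Sigma$ with the contact form $\alpha=dz-p\,dy$ and write $J^1_r\Sigma=\{|z|<r,\ |p|<r\}$. The map
\begin{equation}\label{cone}
(E;y,p,z)\longmapsto z\,dE+Ep\,dy\ \in T^*_{(E,y)}\big((0,\infty)\times\Sigma\big)
\end{equation}
is a symplectomorphism from the symplectization $((0,\infty)\times J^1\Sigma,d(E\alpha))$ to $T^*((0,\infty)\times\Sigma)$.

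\subsection{Rotations}

A \emph{round annulus} in $\R^{n-1}$, $n\geq3$, is a translate of
\[
\{\rho\leq|(y_1,y_2)|\leq2\rho,\ |(y_3,\dots,y_{n-1})|\leq\rho\},\qquad\rho>0.
\]
We denote by $\partial_\theta$ the generator of the rotations about its axis, and by $P=\eta(\partial_\theta)$ the corresponding angular momentum on $T^*\R^{n-1}$.

\begin{lem}\label{rot}
Let $\varphi$ be a rotation invariant function supported in a round annulus, and let $\chi:\R\to[0,1]$ be smooth. The time $b$ flow $R^b$ of the Hamiltonian $\varphi(y)\chi(P)$ rotates $(y,\eta)$ by the angle $b\varphi(y)\chi'(P)$ and adds $-b\chi(P)\,d\varphi$ to the covector. In particular it increases $|\eta|$ by at most $|b|\max|d\varphi|$.
\end{lem}

\begin{proof}
The Hamiltonian vector field is $\varphi\chi'(P)X_P+\chi(P)X_\varphi$. Since $\varphi$ and $P$ Poisson commute, the fields $X_P$ and $X_\varphi$ commute and both coefficients are constant along their orbits. The flow of $X_P$ is the lifted rotation, which preserves $|\eta|$. The flow of $X_\varphi$ is the translation by multiples of $-d\varphi$.
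\end{proof}

The bound does not involve $\chi'$. A steep cut-off only makes the rotation faster.

\subsection{Loose Legendrian embeddings}

A \emph{formal Legendrian embedding} is an embedding together with a path of monomorphisms from its differential to a monomorphism with Legendrian image.

\begin{defn}\cite{Mu12} (\textbf{Loose chart})
A loose chart for a Legendrian of dimension at least two is a compact Darboux chart in which the Legendrian is the product of a one-dimensional zigzag with a disk, the width of the chart being large compared with the action of the zigzag. The chart must meet the whole Legendrian only in this piece. A link is loose if its components have pairwise disjoint loose charts.
\end{defn}

We only use the following two properties of loose charts. For the relative form of the second one, see also \cite[Section 2]{CM18}.

\begin{thm}\cite{Mu12}\label{murphy}
\begin{itemize}
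\item[(i).] A loose chart contains arbitrarily many disjoint loose charts.
\item[(ii).] Let $N$ be a contact manifold of dimension at least five and let $\Sigma$ be connected. Let $j_a:\Sigma\to N$, $a\in\D^m$, be proper formal Legendrian embeddings which are genuine for $a\in\partial\D^m$. Suppose that they agree with a fixed Legendrian embedding outside a compact set and in a fixed loose chart. Then the family is homotopic to a family of Legendrian embeddings. The homotopy has compact support, is relative to $\partial\D^m$, and keeps a smaller loose chart fixed.
\end{itemize}
\end{thm}

The first consequence provides the fronts of positive slope used in \cite{CFP17,Liu20}.

\begin{lem}\label{slope}
Let $\Sigma\subset N$ be a properly embedded connected Legendrian with a loose chart. Suppose that an open subset of $N$, disjoint from this chart, is identified with $J^1_rO$, where $O\subset\R^{n-1}$ is open, and meets $\Sigma$ in the zero section. Let $A\subset O$ be a round annulus such that the part of $J^1_rO$ above $A$ is closed in $N$. Then there is a compactly supported contact isotopy $\psi_t$ of $N$ such that $p(\partial_\theta)>0$ at all points of $\psi_1(\Sigma)$ above $A$.
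\end{lem}

\begin{proof}
The set $Z=\{y\in A,\ p(\partial_\theta)\leq0\}$ is closed in $N$. Take a small function $\beta\geq0$, positive on $A$ and supported near $A$. The graphs $\{z=0,\ p=t\beta\,d\theta\}$ form a smooth isotopy from $\Sigma$ to a submanifold of $N\setminus Z$. Transport the formal Legendrian structure along this isotopy. By Theorem~\ref{murphy} with $m=0$, applied in $N\setminus Z$, we obtain a Legendrian in $N\setminus Z$ which is formally isotopic to $\Sigma$ in $N$, with a fixed loose chart. By the case $m=1$, applied in $N$, it is Legendrian isotopic to $\Sigma$ with compact support. This isotopy extends to a contact isotopy.
\end{proof}

The second consequence allows the contact structure to vary.

\begin{lem}\label{vary}
Let $\mathcal P$ be the product of a disk and a compact interval, and let $\alpha_a$, $a\in\mathcal P$, be contact forms on $N$, $\dim N\geq5$. Let $j:\Sigma\to N$ be a proper embedding of an open disk, with a family of formal Legendrian structures for $\alpha_a$. Suppose that these are genuine outside a compact set $\Sigma_c$ and for $a\in\partial\mathcal P$. Suppose also that there is a loose chart $U$ near which they are genuine and $\ker\alpha_a$ is independent of $a$. Then the family is homotopic, with compact support and relative to $\partial\mathcal P$, to a family of Legendrian embeddings for $\alpha_a$.
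\end{lem}

\begin{proof}
Let $q=\dim\mathcal P$ and choose disjoint loose charts $U_0,\dots,U_q\subset U$. Choose open sets $N_0\Subset N_1\Subset\dots\Subset N_{2q+2}\Subset N$ which contain $\Sigma_c\cup U$ and meet $\Sigma$ in disks. Triangulate $\mathcal P$ finely and pick a vertex $a_\sigma$ in each simplex $\sigma$. Gray's flow exists for a short time on compact sets. It gives contact embeddings
\[
\gamma_a:(N_{2q+1},\ker\alpha_{a_\sigma})\to(N,\ker\alpha_a),\qquad a\in\sigma,
\]
so close to the inclusion that $N_{2d}\subset\gamma_a(N_{2d+1})\subset N_{2d+2}$ for $0\leq d\leq q$. They are the identity near $U$. By the Legendrian isotopy extension theorem, we may also assume that they fix $\Sigma$ outside a small neighborhood of $\Sigma_c$.

Suppose inductively that the family is genuine over $\partial\mathcal P$ and over the $(d-1)$-skeleton, that it has been modified only in a compact subset of $N_{2d}$, and that it is unchanged near $U_d,\dots,U_q$. Let $\sigma$ be a $d$-simplex not contained in $\partial\mathcal P$. Pull the family over $\sigma$ back by $\gamma_a$, and apply Theorem~\ref{murphy} in $N_{2d+1}\setminus(U_{d+1}\cup\dots\cup U_q)$ with the loose chart $U_d$. The source is still connected, as its dimension is at least two. Push the homotopy forward by $\gamma_a$; it is supported in $N_{2d+2}$. Extend it, as a homotopy of formal Legendrian embeddings, over the simplices of higher dimension. This completes the inductive step.
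\end{proof}

\subsection{Formal embeddings}\label{formal}

Let $(M,\lambda_M)$ be either $(L,0)$ or an exact symplectic manifold of dimension $2n$. A \emph{formal embedding} $M\to X$ is an embedding $f$ with a path of monomorphisms $F_s$ over $f$ such that $F_0=df$ and $F_1^*\omega=d\lambda_M$. In the second case we call it a formal symplectic embedding, and a genuine one is exact if $f^*\lambda-\lambda_M$ is exact. Formal isotropic embeddings are defined in the same way. So are formal totally real embeddings, for an almost complex structure $J$ compatible with $\omega$.

We use two theorems of Gromov; see \cite[Sections 12.4 and 19.4]{EMi02} and \cite[Chapter 7]{CE12}.

\begin{thm}\cite{Gr86}\label{gromov}
In each of the following cases, a $\D^m$-family of formal embeddings which is genuine over $\partial\D^m$ and near a closed subset $C$ of the source is homotopic to a genuine family. The homotopy is relative to $\partial\D^m$ and $C$, and is $C^0$-small on the underlying maps.
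\begin{itemize}
\item[(i).] Isotropic embeddings of a disk $\Delta$ of dimension $d<n$, where $C$ is a collar of $\partial\Delta$ and, if $d=2$, we have $\int_\Delta f_k^*\omega=0$.
\item[(ii).] Totally real embeddings of an $n$-manifold in which $C$ has relatively compact complement.
\end{itemize}
\end{thm}

The Lagrangian monomorphisms into a Hermitian vector space are a canonical deformation retract of the totally real ones of the same dimension. Indeed, fix a metric on the source, write the complexified map as $uS$ with $u$ unitary and $S$ positive Hermitian, and move $S$ linearly to its real part.

The next lemma is standard. We include it in order to keep track of exactness.

\begin{lem}\label{handle}
Let $f_k:M\to X$, $k\in\D^m$, be formal embeddings and let $g_k$ be functions on $M$. Suppose that $f_k$ is genuine with $f_k^*\lambda-\lambda_M=dg_k$ near a closed set $C$, and everywhere when $k\in\partial\D^m$. Let $\Delta\subset M$ be an isotropic $d$-disk which meets $C$ in a collar of its boundary. Assume either that $d<n$, or that $d=n$ and the restriction of the family to $\Delta$ is genuine. Then $f_k$ and $g_k$ can be deformed, relative to $C$ and $\partial\D^m$, so that the same conditions hold near $C\cup\Delta$.
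\end{lem}

\begin{proof}
If $d=2$, Stokes' formula gives $\int_\Delta f_k^*\omega=0$. Hence for $d<n$ we can make the restriction to $\Delta$ genuine by Theorem~\ref{gromov}(i). If $d=1$, we then replace a piece of the arc by a thin helix around it, winding in a symplectic normal plane. This changes $\int_\Delta f_k^*\lambda$ by any desired amount, so we can arrange that $\int_\Delta(f_k^*\lambda-\lambda_M-dg_k)=0$. These deformations extend to $M$ by isotopy extension and homotopy lifting.

Along $\Delta$, the path $F_s$ is now constant on $T\Delta$. It is therefore realized by an isotopy of $f_k$ which is fixed on $\Delta$. After this isotopy, $f_k^*\omega-d\lambda_M$ vanishes at all points of $\Delta$. A Moser isotopy, tangent to the identity along $f_k(\Delta)$, makes $f_k$ genuine near $\Delta$. There the closed form $f_k^*\lambda-\lambda_M-dg_k$ has no periods relative to $C$, so we can absorb it into $dg_k$.
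\end{proof}

\section{Families of Lagrangian embeddings}

This section contains the proof of Theorem~\ref{main}. In part A we deform the family until it looks like the graph of a non-closed form $h\,dx$ in a cotangent bundle. In part B we approximate such a graph by a Lagrangian. Part C puts the two together.

\begin{proof}
We write the proof for $L$ connected. In general, the same constructions are carried out simultaneously, in disjoint regions, for all components. It suffices to find a homotopy during which the embeddings over $\partial\D^m$ remain genuine and exact. Such a homotopy can be made stationary over $\partial\D^m$ by inserting a collar.

\bigskip
\textbf{A. Reduction to the graph of $h\,dx$}

\smallskip
\emph{Step 1}. \textbf{We solve the problem outside a disk.}
Take a compact connected domain of $L$, outside the interior of which the family equals $f_\infty$. It has a handle decomposition relative to its boundary with exactly one $n$-handle. Apply Lemma~\ref{handle} successively to the cores of the other handles. Then $f_k$ is genuine outside a compact subset of the interior of an $n$-disk $Q_0\subset L$. Moreover $f_k^*\lambda=dg_k$ there, and everywhere for $k\in\partial\D^m$, with $g_k=g$ outside a compact set.

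Since $\D^m$ is contractible, this family of exact embeddings of $L\setminus\Int Q_0$ is induced by a family of compactly supported Hamiltonian diffeomorphisms. Composing with their inverses, we may assume that $f_k$ does not depend on $k$ near $L\setminus\Int Q_0$.

\smallskip
\emph{Step 2}. \textbf{We make the family totally real and choose a slicing.}
Fix a compatible $J$ which, on the negative end, preserves $\ker\alpha$ and sends $w\partial_w$ to the Reeb field. By Theorem~\ref{gromov}(ii) and the retraction described after it, we can deform the family inside $Q_0$ so that the paths $F_s$ consist of totally real monomorphisms. In particular each $f_k$ is totally real.

Choose an interval $I=[w_1,w_2]$ so deep in the negative end that all $f_k(L)$ coincide with the cylinder over $\Lambda$ in $\{w\leq2w_2\}$, with $g_k=0$ there. We also require $Q_0$ to be disjoint from this part of $L$. Let $U\subset Y$ be a loose chart and put $T=I\times U$.

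There is an embedded cylinder
\[
Q=I\times B\subset L,\qquad\text{with coordinates }(x,y),
\]
where $B\subset\R^{n-1}$ is a closed ball, with the following properties. Its interior contains $Q_0$. The band $I\times(U\cap\Lambda)$ lies in $I\times\Int B$, and $x=w$ near this band. To find $Q$, start from the product of $I$ with a disk of $\Lambda$ which contains $U\cap\Lambda$ in its interior. Then apply a diffeomorphism of $L$, supported away from the band, which takes a small disk inside this product onto $Q_0$. We call the disks $\{c\}\times B$ \emph{slices}.

\smallskip
\emph{Step 3}. \textbf{We make the slices Legendrian.}
Since $f_k$ is totally real, there are functions $x_k$ near $f_k(Q)\cup T$ such that
\[
x_k\circ f_k=x,\qquad dx_k\circ J\circ df_k=0,\qquad x_k=w\ \text{ near }T.
\]
The last two conditions are compatible by the choice of $J$. The second one says that the nonzero field $X_{x_k}=-J\nabla x_k$ is orthogonal to $f_k(Q)$.

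Choose functions $H_k$ which vanish near $T$ and satisfy $H_k\circ f_k=-g_k$. Near $T$, the Liouville field of $\lambda+dH_k$ is positively transverse to the level sets of $x_k$. Adding $dH'$ to a Liouville form changes the derivative of $x_k$ along the Liouville field by $-dH'(X_{x_k})$. As $X_{x_k}$ is normal to $f_k(Q)$, we can choose $H'_k$ vanishing on $f_k(Q)$ and near $T$ such that this quantity is nonnegative along $f_k(Q)$, and as large as we like outside a small neighborhood of $T$. We obtain forms
\[
\lambda_k=\lambda+dH_k+dH'_k
\]
which restrict to contact forms on the level sets of $x_k$ near $f_k(Q)\cup T$. The Reeb fields are parallel to $X_{x_k}$. The slices are Legendrian outside $Q_0$, and everywhere for $k\in\partial\D^m$. The slice at level $c$ has the loose chart $\{c\}\times U$.

Next we give the slices formal Legendrian structures. Along $f_k(Q)$, let $\mathcal C$ be the complex hyperplane orthogonal to $\nabla x_k$ and $J\nabla x_k$. It is tangent to the level set, and the tangent space of the slice is a totally real subspace of it. First move the differential of the slice to a Lagrangian monomorphism into $\mathcal C$ by the canonical retraction. Then slide $\mathcal C$ along $X_{x_k}$ to the contact hyperplane. This path is constant where the slice is already Legendrian.

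Conversely, consider formal Legendrian embeddings of the slices into the corresponding level sets. They determine a formal Lagrangian embedding of $Q$. It remains only to choose the path $v_s$ of images of $\partial_x$. We require that $v_0$ be the derivative in the $x$-direction, that $dx_k(v_s)>0$, and that $v_1$ be $\omega$-orthogonal to the final image of the tangent space of the slice. These choices form a nonempty convex set.

For the structures defined above, this procedure returns the formal Lagrangian structure of Step 2, up to homotopy. Indeed, keep $v_s$ constant during the retraction, then move it linearly to an $\omega$-orthogonal vector, and keep it $\omega$-orthogonal during the sliding. The monomorphisms obtained are totally real, in the first two stages because $v_s\notin\mathcal C$ and in the last one because they are Lagrangian. The space of paths of totally real monomorphisms from $df_k$ to a Lagrangian one is contractible, which proves the assertion.

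In the level set $\{x_k=c\}$, take a thin open neighborhood of the union of $f_k(\{c\}\times\Int B)$ and $\{c\}\times U$ which meets $f_k(L)$ only in this open slice. Using tubular neighborhoods, identify all these open sets with one manifold, and apply Lemma~\ref{vary} with $(k,c)\in\D^m\times I$. Different slices stay in different level sets. Thus we get a homotopy of formal Lagrangian embeddings of $L$, supported in $\Int Q$ and relative to $\partial\D^m$. We still denote the result by $f_k$. All its slices are Legendrian.

\smallskip
\emph{Step 4}. \textbf{We identify a neighborhood.}
The closed form $f_k^*\omega$ vanishes on the slices and near $\partial Q$. Hence it equals $dx\wedge\beta_k$, where $\beta_k$ is closed on each slice. Since $\partial B$ is connected, there are unique functions $h_k$, compactly supported in $\Int Q$, with
\[
f_k^*\omega=dx\wedge dh_k .
\]
They vanish for $k\in\partial\D^m$. Let $(\xi,\eta)$ be the fiber coordinates on $T^*Q$ dual to $(x,y)$. The section $h_k\,dx$ pulls the symplectic form of $T^*Q$ back to the same form $dx\wedge dh_k$.

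Along $f_k(Q)$, let $\Pi_k$ be the span of $X_{x_k}$ and of a Lagrangian complement to the slice in the contact hyperplane. It is a field of Lagrangian planes transverse to $f_k(Q)$. We may take $v_s-v_0\in\Pi_k$ in Step 3, so that
\begin{equation}\label{vertical}
F_s-df_k\ \text{ takes values in }\Pi_k .
\end{equation}
The formal Lagrangian structures on $f_k$ which satisfy \eqref{vertical} form a convex set.

Choose $w_0$ so small that $Q$ is disjoint from $\{w\leq2w_0\}$ and all $f_k(L)$ are cylindrical there. A standard neighborhood $J^1_{r_0}\Lambda\subset Y$ and formula \eqref{cone} give a Weinstein chart for this part of $L$, which we call the \emph{conical chart}. Extend $\Pi_k$ to a Lagrangian complement along all of $L$ which is vertical in the conical chart.

Put $X_0=\{w<w_0\}\subset X$. Use the conical chart to glue $X_0$ to a neighborhood of the zero section of $T^*L$ which contains $T^*Q$. We obtain a symplectic manifold $X'$ containing $L$ as a Lagrangian. For a function $h$ supported in $\Int Q$, let $\mathcal T_h$ be the diffeomorphism of $X'$ which adds $h\,dx$ in $T^*Q$ and is the identity elsewhere.

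There is a unique symplectic isomorphism from $TX'$ along $\mathcal T_{h_k}(L)$ to $TX$ along $f_k(L)$ which matches the two embeddings and takes the vertical planes to $\Pi_k$. By the parametric and relative form of Weinstein's neighborhood theorem, there are an open set $\cN\supset X_0\cup L$ and symplectic embeddings
\begin{equation}\label{psi}
\Psi_k:\mathcal T_{h_k}(\cN)\to X,\qquad\Psi_k\circ\mathcal T_{h_k}|_L=f_k,
\end{equation}
which induce this isomorphism and are the identity on $X_0$.

\bigskip
\textbf{B. Approximation of the graph}

\smallskip
We construct Lagrangian embeddings $\ell_{k,\tau}:L\to X'$, $\tau\in[0,1]$, and a function $\vartheta:[0,1]\to[0,1]$ with $\vartheta(0)=0$ and $\vartheta(1)=1$, such that:
\begin{itemize}
\item[(a)] $\ell_{k,0}$ is the inclusion;
\item[(b)] $\ell_{k,\tau}(L)\subset\mathcal T_{\vartheta(\tau)h_k}(\cN)$;
\item[(c)] $\ell_{k,\tau}$ is the inclusion outside a compact subset of a contractible open set $\Omega\subset L$ which contains $\Int Q$.
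\end{itemize}
Fix $\eps>0$ such that the subset $\{|\xi|\leq2\eps,\ |\eta|\leq2\eps\}$ of $T^*Q$ lies in $\cN$.

\smallskip
\emph{Step 1}. \textbf{We choose annuli and walls.}
Let $\varphi\geq0$ be a rotation invariant function of integral one, supported in a very small round annulus centered at the origin. The convolution of $h_k$ with $\varphi$ in the variable $y$ is uniformly close to $h_k$. Replacing this convolution by a Riemann sum, we get
\begin{equation}\label{approx}
\Big|h_k(x,y)-\sum_i a_i(k,x)\varphi_i(y)\Big|<\eps .
\end{equation}
The sum is finite. Each $\varphi_i$ is a translate of $\varphi$, supported in a round annulus $A_i\subset\Int B$. The smooth functions $a_i$ vanish for $x$ near $\partial I$. Choose $\delta>0$ with
\begin{equation}\label{delta}
3\delta\sum_i\max|a_i|\,\max|d\varphi_i|<\eps .
\end{equation}

For each $i$, choose finitely many points of $\Int I$ which cut $I$ into intervals shorter than $\delta$. We require the last of them to lie beyond the support of $a_i(k,\cdot)$ for all $k$, and the points chosen for different $i$ to be distinct. List all these points as $c_1<c_2<\cdots$, and let $i(j)$ be the index to which $c_j$ belongs. We call $\{c_j\}\times B$ the $j$-th \emph{wall}. Put
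\[
b_j(k)=\int_{c}^{c_j}a_{i(j)}(k,x)\,dx ,
\]
where $c$ is the preceding point with the same index, or $w_1$ if there is none. The annuli and the walls do not depend on $k$.

\smallskip
\emph{Step 2}. \textbf{We connect each wall to a loose chart.}
By Theorem~\ref{murphy}(i), choose disjoint loose charts $U_j\subset Y$, one for each wall. Choose disjoint coordinate disks $\{|u|\leq2,\ |v|\leq2\}\subset\Lambda$, where $u\in\R$ and $v\in\R^{n-2}$, such that $U_j\cap\Lambda$ lies in the box $\{-1<u<0,\ |v|<1\}$ of the $j$-th disk.

Enlarge the $j$-th wall slightly, and join it by a thin strip along an arc to the half-cylinder $\{w\leq w_0,\ u=1,\ |v|<1\}\subset L$. The result is a hypersurface $H_j\subset L$ diffeomorphic to an open disk. Since $n\geq3$, we can make these hypersurfaces have disjoint closures, and we can make $H_j$ meet $Q$ only in the wall and $\{w\leq w_0\}$ only in the half-cylinder. We drop the index $j$ for the rest of this step.

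Choose smooth functions $\mu(u)$ and $\kappa(u)$ with $\mu'\leq0$ and $\kappa'\geq0$, such that
\[
\mu=1,\ \kappa=0\ \text{ for }u\leq0,\qquad\mu=1-u,\ \kappa=1\ \text{ near }u=1 .
\]
On the region $\{u<1\}$ of the negative end of $L$, put
\[
E=w\mu(u),\qquad u'=u+w\kappa(u).
\]
The Jacobian of $(E,u')$ with respect to $(w,u)$ is $\mu(1+w\kappa')-w\mu'\kappa$. It is positive, also at $u=1$. Moreover $u'$ increases with $u$ along each level curve of $E$. Hence $(E,u',v)$ are coordinates. For small $E$, a level set of $E$ crosses the box at height $w=E$ and then climbs along $H$.

Let $\Sigma$ be the open disk obtained by gluing $\{-1<u'<1+w_0,\ |v|<1\}$ to $H$ along the half-cylinder, by $u'=1+w$. Near $u'=1+w_0/2$ our coordinates extend to $E=0$ and give a one-sided collar of $H$. Extend this collar along the remaining, relatively compact, part of $H$. For small $E_0$ we obtain an open embedding
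\[
e:(0,E_0)\times\Sigma\to L .
\]
It is given by the coordinates $(E,u',v)$ for $u'\leq1+w_0/2$. We choose the collar so that $e(E,y)=(c\pm E,y)$ along the wall, where the sign plays no role.

Compose \eqref{cone} with the cotangent lift of $e$. This gives a symplectic embedding $\iota:(0,E_0)\times J^1_r\Sigma\to T^*L$. We check that its image lies in $\cN$ when $r$ is small. Over the collar, the covectors $z\,dE+Ep\,dy$ have size $O(r)$. For $u'\leq1+w_0/2$, the covector $z\,dE+E(p_u\,du'+p_v\,dv)$ corresponds in the conical chart to the point of $J^1\Lambda$ with coordinates
\[
\tilde z=\mu z+w\mu\kappa\,p_u,\qquad\tilde p_u=\mu'z+\mu(1+w\kappa')p_u,\qquad\tilde p_v=\mu p_v .
\]
These are $O(r)$, uniformly as $E\to0$, as required.

For $u\leq0$ the formulas reduce to $(\tilde z,\tilde p)=(z,p)$ and $w=E$. So over the box, $\iota$ is just the inclusion into the negative end. Let $U'$ be a small open neighborhood of the loose chart. For small $r$, it meets the $O(r)$-neighborhood of $\Lambda$ only over the box. Therefore
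\[
N=U'\cup J^1_r\Sigma
\]
is a manifold with a contact form $\alpha$, in which $\Sigma$ is a properly embedded Legendrian with a loose chart. The map $\iota$ extends by the inclusion to a symplectic embedding
\[
\iota:\big((0,E_0)\times N,\,d(E\alpha)\big)\to\cN,\qquad\iota^{-1}(L)=(0,E_0)\times\Sigma .
\]

We take $r$ and $E_0$ so small that the images belonging to different walls are disjoint, that $E_0<\delta$, and that the intervals $[c_j-E_0,c_j+E_0]$ are disjoint and contained in $\Int I$. We may also assume that the image of $\iota$ meets $T^*Q$ only in the points
\begin{equation}\label{overQ}
(x,y,\xi,\eta)=(c\pm E,\ y,\ \pm z,\ Ep),\qquad y\in B,
\end{equation}
and that $|\xi|<\eps$ and $|\eta|<\eps$ at these points.

\smallskip
\emph{Step 3}. \textbf{We create positive slopes near each wall.}
Apply Lemma~\ref{slope} to $\Sigma\subset N$ and the annulus $A=A_{i(j)}$. The part of $\psi_1(\Sigma)$ above $A$ is compact. Hence on this part
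\[
0<p_-\leq p(\partial_\theta)\leq p_+
\]
for some constants $p_\pm$. The isotopy $\psi_t$ lifts to a Hamiltonian isotopy of the symplectization of $N$, which changes $E$ by a factor between $C^{-1}$ and $C$ for some $C\geq1$. Choose $0<E_1<E_2$ with
\[
C^2E_2<E_0,\qquad p_+E_1<p_-E_2 .
\]
Multiply the lifted Hamiltonian by a function of $E$ which is compactly supported in $(0,E_0)$ and equals one on $[C^{-2}E_1,C^2E_2]$. The new isotopy has compact support. Inside $[E_1,E_2]\times N$, its time one image of the cylinder over $\Sigma$ is the cylinder over $\psi_1(\Sigma)$.

Transport these isotopies to $X'$ by the embeddings $\iota$, for all walls at once. They move $L$ inside $\cN$ to a Lagrangian $L^\sharp$. This motion defines $\ell_{k,\tau}$ for $\tau\leq1/2$, and we put $\vartheta=0$ on this interval. On $L^\sharp\cap T^*Q$ we have $|\xi|<\eps$ and $|\eta|<\eps$.

Let $I_j=\{c_j\pm E: E_1\leq E\leq E_2\}$ be the interval so obtained near the $j$-th wall, and let $P_j$ be the angular momentum of $A_{i(j)}$. By \eqref{overQ}, we have $p_-E\leq P_j\leq p_+E$ on the part of $L^\sharp$ above $I_j\times A_{i(j)}$. So the values of $P_j$ near the two ends of $I_j$ lie in disjoint compact intervals. We can therefore choose $\chi_j:\R\to[0,1]$ such that, on this part of $L^\sharp$,
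\begin{equation}\label{ends}
\chi_j(P_j)=\begin{cases}0&\text{near the left end of }I_j,\\ 1&\text{near the right end of }I_j,\end{cases}
\end{equation}
and $\chi_j'(P_j)=0$ near both ends.

\smallskip
\emph{Step 4}. \textbf{We rotate.}
For $j\geq0$ put
\[
S_{k,j}(x,y)=\sum_i\varphi_i(y)\int_{w_1}^xa_i(k,x')\,dx'-\sum_{j'\leq j}b_{j'}(k)\,\varphi_{i(j')}(y).
\]
Let $R_j^b$ be the flow of $\varphi_{i(j)}(y)\chi_j(P_j)$ on $T^*Q$. It preserves $x$ and $\xi$, and acts on $(y,\eta)$ as in Lemma~\ref{rot}. For $\vartheta\in[0,1]$, we move the points of $L^\sharp\cap T^*Q$ as follows.
\begin{itemize}
\item If $x$ lies between $I_j$ and $I_{j+1}$, we add the covector $\vartheta\,dS_{k,j}$. This includes the region before the first interval, where $j=0$, and the region after the last one.
\item If $x\in I_j$, we first apply $R_j^{\vartheta b_j(k)}$ and then add $\vartheta\,dS_{k,j-1}$.
\end{itemize}
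By \eqref{ends} and Lemma~\ref{rot}, the map $R_j^{\vartheta b_j}$ fixes $L^\sharp$ near the left end of $I_j$, and translates it by $-\vartheta b_j\,d\varphi_{i(j)}$ near the right end. Thus the formulas fit together smoothly. They give the identity near $\partial Q$. For $x$ near $w_2$, this is because the numbers $b_j$ with $i(j)=i$ add up to $\int_Ia_i$.

Each formula is the restriction of a symplectomorphism of $T^*Q$ which preserves $x$. Hence the result is an embedded Lagrangian. Letting $\vartheta(\tau)$ increase from $0$ to $1$, we define $\ell_{k,\tau}$ for $\tau\geq1/2$.

Let us check (b). At a point $(x,y,\xi,\eta)$ of the new Lagrangian, $\xi$ differs from $\vartheta\sum_ia_i(k,x)\varphi_i(y)$ by less than $\eps$. By \eqref{approx},
\[
|\xi-\vartheta h_k(x,y)|<2\eps .
\]
In the region where $S_{k,j}$ is used, the coefficient of $\varphi_i$ in it is an integral of $a_i$ over an interval shorter than $2\delta$. By Lemma~\ref{rot}, the rotation increases $|\eta|$ by at most $\delta\max|a_{i(j)}|\max|d\varphi_{i(j)}|$. So \eqref{delta} gives $|\eta|<2\eps$, and (b) follows.

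For (c), let $\Omega$ be the union of $\Int Q$ and of the images of the embeddings $e$. These images are disjoint and contractible, and each meets $\Int Q$ in a contractible set. Hence $\Omega$ is contractible.

\bigskip
\textbf{C. Conclusion}

\smallskip
Put $h_{k,\tau}=(1-\vartheta(\tau))h_k$. By (b), the embeddings
\[
f_{k,\tau}=\Psi_k\circ\mathcal T_{h_{k,\tau}}\circ\ell_{k,\tau}:L\to X
\]
are well defined. In the coordinate trivialization of the tangent bundle of $T^*Q$, the differential of $\mathcal T_h$ is $\mathrm{Id}+dh\otimes\partial_\xi$. Hence
\[
F_s=d\Psi_k\circ\big(\mathrm{Id}+(1-s)\,dh_{k,\tau}\otimes\partial_\xi\big)\circ d\ell_{k,\tau}
\]
is a formal Lagrangian structure on $f_{k,\tau}$.

For $\tau=0$ we have $f_{k,0}=f_k$ by \eqref{psi}, and this structure satisfies \eqref{vertical}. So it is linearly homotopic to the one obtained in part A. For $\tau=1$, and for $k\in\partial\D^m$, we have $h_{k,\tau}=0$ and $f_{k,\tau}$ is genuine.

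It remains to see that these genuine embeddings are exact. By (c) and Step 1 of part A, the closed form $f_{k,\tau}^*\lambda-dg_k$ has compact support in $\Omega$. Since $H^1_c(\Omega;\R)\cong H_{n-1}(\Omega;\R)=0$, it has a compactly supported primitive. This proves Theorem~\ref{main}.
\end{proof}

\section{Applications}

We now turn to flexible Weinstein domains. We first prove the h-principle for their embeddings, and then deduce the statements on symplectomorphisms and displacement. Throughout, $(W,\lambda_W)$ has dimension $2n\geq6$ and is obtained from a subcritical domain $W_0$ by attaching $n$-handles along a loose link $\Lambda\subset\partial W_0$. We denote by $K_0\subset K$ the skeleta of $W_0$ and $W$, and by $Z^t$ the Liouville flow of $\widehat W$.

\subsection{Embeddings of flexible Weinstein domains}

\begin{proof}[Proof of Theorem~\ref{domains}]
Apply Lemma~\ref{handle} successively to the cores of the subcritical handles. The family becomes genuine and exact near $K_0$. We replace $W_0$ by $Z^{-t}(W_0)$ with $t$ large, so that this holds near $W_0$. After composing with a family of compactly supported Hamiltonian diffeomorphisms, $f_k$ equals a fixed embedding $f$ near $W_0$. After adding the differential of a compactly supported function to $\lambda$, we have $f^*\lambda=\lambda_W$ there.

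The manifold $X\setminus f(K_0)$ has the negative end $f(W_0\setminus K_0)\cong(0,1]\times\partial W_0$. The set $L=K\setminus K_0$ is a disjoint union of open Lagrangian disks whose negative end is the loose link $\Lambda$. The restrictions $f_k|_L$ are formal Lagrangian embeddings into $X\setminus f(K_0)$. For $k\in\partial\D^m$ they are genuine, and they are exact because $H^1_c(L;\R)=0$.

Theorem~\ref{main} makes these restrictions genuine by a compactly supported homotopy. By isotopy extension and homotopy lifting, this extends to a homotopy of formal symplectic embeddings of $W$ which is fixed near $K_0$. Finally, the case $d=n$ of Lemma~\ref{handle} makes the family genuine and exact near $K$.
\end{proof}

A path of exact symplectic embeddings of a neighborhood of $K$ is induced, on a smaller neighborhood, by a compactly supported Hamiltonian isotopy. So the case $m=1$ gives the following.

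\begin{cor}\label{unique}
If two exact symplectic embeddings $f_0,f_1:W\to X$ are formally isotopic, there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $X$ such that $\psi\circ f_0=f_1$ near $K$.
\end{cor}

\subsection{Symplectomorphisms and displacement}

\begin{proof}[Proof of Corollary~\ref{appl}]
In both parts the condition is clearly necessary.

(i). Let $\phi_0$ and $\phi_1$ be exact symplectomorphisms whose restrictions to $W$ are formally isotopic. Corollary~\ref{unique} gives a Hamiltonian diffeomorphism $\psi$ such that $\phi=\phi_1^{-1}\psi\phi_0$ is the identity on a neighborhood $O$ of $K$. The symplectomorphism $Z^t\phi Z^{-t}$ is the identity on $Z^t(O)$, and this set contains any given compact set for all large $t$. Letting $t$ run through $[0,\infty]$, we get an isotopy from $\phi$ to the identity. Hence $\phi_0$ is symplectically isotopic to $\phi_1$.

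(ii). Let $f_t:W\to\widehat W$ be a smooth isotopy from the inclusion to an embedding into $\widehat W\setminus W$. By homotopy lifting, it underlies a path of formal symplectic embeddings starting at the genuine inclusion. Apply Theorem~\ref{domains} with $m=0$ and $X=\widehat W\setminus W$. It lets us assume that $f_1$ is genuine and exact on $W'=Z^{-t}(W)$ for some large $t$.

By Corollary~\ref{unique} for $W'$, there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $\widehat W$ which equals $f_1$ near $K$. It displaces $Z^{-s}(W)$ from itself when $s$ is large. Then $Z^s\psi Z^{-s}$ is a compactly supported Hamiltonian diffeomorphism which displaces $W$.
\end{proof}

For example, let $M$ be a closed connected manifold of dimension at least three. The flexible Weinstein structure on the disk cotangent bundle of $M$ is Hamiltonian displaceable in its completion if and only if the Euler characteristic of $M$ vanishes. None of these domains is subcritical, since each has nonzero mod $2$ homology in the middle dimension.

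The assumption $n\geq3$ enters through Murphy's theorem and through the round annuli, which need slices of dimension at least two.

\begin{quest}
Let two exact Lagrangian caps of a Legendrian knot in $S^3$ be formally isotopic. Do they become Hamiltonian isotopic after the knot and the caps are stabilized sufficiently many times?
\end{quest}

\end{document}
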